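\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\BK}{BK}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddb}{\partial\bar\partial}

\title{\huge\bf Heat semigroup, bisectional curvature and collapsed K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complete K\"ahler manifolds whose holomorphic bisectional curvature is bounded from below, with no assumption on the volume. First we show that the heat semigroup turns an almost linear function into a function without critical points. Then we apply this to collapsing sequences. We prove that every Gromov-Hausdorff limit of such manifolds is a topological manifold on an open dense set of full measure, and that Yamaguchi's fibration theorem holds for them. Both statements are false for Riemannian manifolds with only a lower Ricci bound.
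\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be the Gromov-Hausdorff limit of a sequence of complete Riemannian manifolds $M_i$ of fixed dimension. If the sectional curvatures are uniformly bounded from below, then $X$ is a manifold on an open dense set \cite{BGP}. If moreover $X$ is a closed Riemannian manifold, then $M_i$ is eventually a fibre bundle over $X$, by Yamaguchi's extension \cite{Ya} of a theorem of Fukaya \cite{Fu}. Under a lower Ricci bound Cheeger and Colding \cite{CC97} obtained both conclusions for non-collapsing sequences. For collapsing sequences both fail. Anderson \cite{An} disproved the fibration theorem, and Hupp, Naber and Wang \cite{HNW} answered a long-standing question by constructing limits in which no open set is a manifold. See also \cite{Zh}, and \cite{BD} for two-dimensional limits.

In K\"ahler geometry the natural condition between these two is a lower bound on the holomorphic bisectional curvature $\BK$. Non-collapsed limits are well understood here: after the work of Liu \cite{Liu}, Lee and Tam \cite{LT} showed that they are complex manifolds, and Lott \cite{Lott} studied their comparison geometry. Dai and Liu \cite{DL} have recently treated non-collapsed K\"ahler limits under a Ricci bound alone. All these results need a lower volume bound. The K\"ahler condition by itself does not remove the difficulties of collapse: in Foscolo's Ricci-flat K3 surfaces \cite{Fo} the collapsing circles degenerate over smooth points of the limit. So we are led to the following question:\\

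\noindent Do the generic manifold structure of the limit and the fibration theorem survive collapse under a lower bound on the bisectional curvature?\\

We show that both do, in every dimension. The paper has three sections. The first one recalls what we need on the heat operator $P_t=e^{t\Delta}$ and on Ricci limit spaces. The second one is analytic. Given a point $x$ and a non-constant real function $u$, we consider the energy and the frequency
$$E(t):=P_t|\partial u|^2(x),\qquad \nu(t):=tE'(t)/E(t),$$
and we measure how far $u$ is from being pluriharmonic by the Kato-type quantity
\begin{equation}\label{kappa}
\kappa^2:=\sup_{0<t\leq2}P_t|\ddb u|^2(x)+\int_0^2P_t|\nabla\ddb u|^2(x)\,dt.
\end{equation}
We call $u$ \emph{admissible} if it is smooth and $\partial u$, $\ddb u$, $\partial\Delta u$, $\ddb\Delta u$ are bounded.

\begin{teo}\label{freqx}
There are constants $\varepsilon_0,C>0$, depending only on $n$, with the following property. Let $M$ be a complete K\"ahler manifold of complex dimension $n$, let $x\in M$ and let $u$ be admissible and non-constant. Assume that for some $0<\varepsilon\leq\varepsilon_0$ and $\tau\in[1/2,1]$
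$$\BK\geq-\varepsilon,\qquad \kappa^2\leq\varepsilon^2E(\tau),\qquad \nu(\tau)\leq\varepsilon.$$
Then $\nu\leq C\varepsilon$ on $(0,\tau]$, and $du(x)\neq0$.
\end{teo}

Functions satisfying these hypotheses are supplied by the heat operator itself. It commutes with $\ddb$, and on $(1,1)$-forms it is dominated by the scalar heat operator. This turns the integral smallness of the complex Hessian of an almost linear function into smallness of $\kappa$.

The third section contains the geometric results. We say that a metric space $(M,d)$ is \emph{$(k,\delta)$-split at $x$ at scale $r$} if $(M,r^{-1}d,x)$ has pointed Gromov-Hausdorff distance less than $\delta$ from $(\R^k\times Z,(0,z))$ for some pointed proper metric space $(Z,z)$.

\begin{teo}\label{splitx}
For every $n$, $k$ and $\varepsilon>0$ there is $\delta>0$ such that the following holds. If a complete K\"ahler manifold of complex dimension $n$ with $\BK\geq-\delta$ is $(k,\delta)$-split at $x$ at scale $1$, then it is $(k,\varepsilon)$-split at $x$ at every scale $r\in(0,1]$.
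\end{teo}

Recall from \cite{CN12} that a Ricci limit space has an essential dimension $k$: almost every point is $k$-regular, that is, all its tangent cones are $\R^k$.

\begin{teo}\label{mfdx}
Let $X$ be a pointed measured Gromov-Hausdorff limit of complete K\"ahler manifolds $M_i$ of complex dimension $n$ with $\BK\geq-1$, and let $k$ be its essential dimension. Then every $k$-regular point has an open neighbourhood $V$ such that
\begin{enumerate}
\item $V$ is bi-H\"older homeomorphic to an open ball in $\R^k$;
\item for large $i$ there are open sets $V_i\subset M_i$ and trivial fibre bundles $V_i\to V$ which converge to the identity of $V$, and whose fibres are closed connected manifolds of dimension $2n-k$.
\end{enumerate}
In particular $X$ is a topological $k$-manifold on an open dense set of full measure.
\end{teo}

\begin{teo}\label{fibx}
Let $N$ be a closed connected Riemannian manifold. For every $n$ and $\varepsilon>0$ there is $\delta>0$ such that every closed K\"ahler manifold $M$ of complex dimension $n$ with $\BK\geq-1$ and $d_{GH}(M,N)<\delta$ admits a smooth fibre bundle map $M\to N$ with connected fibres which is an $\varepsilon$-Gromov-Hausdorff approximation.
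\end{teo}

Let us compare these results with the closest earlier work. Huang and Huang \cite{HH} proved a fibration theorem under a lower Ricci bound by \emph{assuming} that almost splitting persists at smaller scales. They call this the generalized Reifenberg condition; see also \cite{HHWZ}. It is known to hold under a lower sectional bound, and under non-collapsing assumptions on local covers. Th.~\ref{splitx} establishes it for the bisectional curvature, where neither Toponogov's theorem nor a volume bound is available.

Several ideas in the proofs come from elsewhere. Parabolic frequency functions go back to Poon \cite{Po}. For holomorphic functions on manifolds with $\BK\geq0$ their monotonicity is due to Ni \cite{Ni04,Ni15}, and it is tied to the matrix Harnack inequality of Cao and Ni \cite{CaoNi}. We run that argument for the form $\partial u$, which is not holomorphic, and show that the errors are summable over all scales. Renormalizing a splitting map by a matrix at each scale is an idea of \cite{CN15,CJN}, and the fibration is assembled by an embedding and a projection as in \cite{Fu}.

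\section{Background material}

\subsection{Bochner formulas}

Throughout, $(M,g)$ is a complete connected K\"ahler manifold of complex dimension $n$, and $C$ denotes positive constants that depend only on $n$ unless stated otherwise. Greek indices refer to a unitary frame, and repeated indices are summed. We write $\BK\geq-K$ if $R(Y,\bar Y,W,\bar W)\geq-K|Y|^2|W|^2$ for all $(1,0)$-vectors $Y,W$. This implies $\Ric\geq-nK$. Up to the end of Section 2 we assume
$$\BK\geq-K,\qquad 0\leq K\leq 1/(8n).$$

We put $\Delta:=\frac12(\nabla_\gamma\nabla_{\bar\gamma}+\nabla_{\bar\gamma}\nabla_\gamma)$, which is one half of the Riemannian Laplacian. For a smooth real function $u$ let $w:=|\partial u|^2=\frac12|\nabla u|^2$, and let $\theta:=\ddb u$ be the Hermitian form $(u_{\alpha\bar\beta})$. The Ricci identities give the following standard formulas, see e.g. \cite{NT,CaoNi}:
\begin{align}
w_{\alpha\bar\beta}&=u_{\gamma\alpha}u_{\bar\gamma\bar\beta}+\theta_{\alpha\bar\gamma}\theta_{\gamma\bar\beta}+R_{\alpha\bar\beta\gamma\bar\lambda}u_{\bar\gamma}u_\lambda+u_{\bar\gamma}\nabla_\gamma\theta_{\alpha\bar\beta}+u_\gamma\nabla_{\bar\gamma}\theta_{\alpha\bar\beta},\label{A}\\
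(\Delta u)_{\alpha\bar\beta}&=\Delta\theta_{\alpha\bar\beta}+R_{\alpha\bar\beta\gamma\bar\lambda}\theta_{\lambda\bar\gamma}-\tfrac12(R_{\alpha\bar\gamma}\theta_{\gamma\bar\beta}+\theta_{\alpha\bar\gamma}R_{\gamma\bar\beta}).\label{B}
\end{align}
Since $\frac12|\nabla^2u|^2=u_{\gamma\alpha}u_{\bar\gamma\bar\alpha}+|\theta|^2$, the trace of \eqref{A} yields
\begin{equation}\label{boch1}
\Delta w\geq\tfrac12|\nabla^2u|^2-nKw+2\,\mathrm{Re}\langle\partial\Delta u,\partial u\rangle.
\end{equation}
If $\theta$ is diagonal with eigenvalues $\theta_\alpha$, the inner product of $\theta$ with the curvature terms of \eqref{B} equals $-\frac12\sum R_{\alpha\bar\alpha\gamma\bar\gamma}(\theta_\alpha-\theta_\gamma)^2$, which is at most $nK|\theta|^2$. Hence
\begin{equation}\label{boch2}
\Delta|\theta|^2\geq|\nabla\theta|^2-2nK|\theta|^2+2\langle\ddb\Delta u,\theta\rangle.
\end{equation}

\subsection{The heat operator}

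Let $p(t,x,y)$ be the kernel of $P_t=e^{t\Delta}$. The facts below use only the lower Ricci bound. They hold for $0<t\leq4$.\\

\noindent\textbf{a)} By \cite{LY} there is $c_0=c_0(n)\geq n$ such that every positive solution $v$ of the heat equation on $M\times(0,\infty)$ satisfies $t\partial_t\log v\geq-c_0$. Moreover $v(y,t)\leq Cv(x,2t)$ if $d(x,y)^2\leq t\leq1$. We set
$$c:=2c_0,\qquad b:=t\partial_tp+cp\geq c_0p.$$
In particular $t^cP_tf(x)$ is non-decreasing in $t$ for every $f\geq0$.\\

\noindent\textbf{b)} The kernel $p$ is bounded above and below by expressions $C_1\vol(B(x,\sqrt t))^{-1}e^{-d(x,y)^2/C_2t}$, and $t|\partial_tp|$ satisfies an upper bound of the same form \cite{LY,SC}. Non-negative subsolutions of the heat equation satisfy the local parabolic $L^1$ mean value inequality \cite{SC}.\\

\noindent\textbf{c)} We have $|\nabla P_th|\leq C\,\mathrm{Lip}(h)$ for Lipschitz $h$, and $|\nabla P_tf|\leq Ct^{-1/2}\|f\|_\infty$ for bounded $f$, see \cite{BGL}.\\

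\noindent\textbf{d)} There is a smooth proper function $\rho\geq1$ with $|\nabla\rho|$ and $|\Delta\rho|$ bounded \cite{SY}. Consequently a bounded subsolution $Q$ of the heat equation satisfies $Q(\cdot,s+t)\leq P_tQ(\cdot,s)$. Each ball $B(y,2)$ supports a cut-off function $\chi$ with $\chi=1$ on $B(y,1)$ and $|\nabla\chi|+|\Delta\chi|\leq C$, see \cite{CC96}.\\

\begin{defi}
A continuous tensor field $f$ is tame if $\int_{B(x,R)}|f|$ grows at most exponentially in $R$.
\end{defi}

By b), tame functions can be integrated against $p$ and $\partial_tp$, and we may differentiate in $t$ under the integral of $fp$.

\begin{lemma}\label{tame}
If $u$ is admissible, then $|\nabla^2u|^2$, $|\nabla\theta|^2$, $\Delta|\theta|^2$ and $\ddb w$ are tame.
\end{lemma}

\begin{proof}
Let $f$ be smooth and bounded, with $\Delta f$ bounded from below. Integrating against the cut-offs in d) shows that $\int_{B(y,1)}|\Delta f|/\vol B(y,2)$ is bounded independently of $y$. So $\Delta f$ is tame by Bishop-Gromov. By \eqref{boch1} and \eqref{boch2} this applies to $f=w$ and $f=|\theta|^2$, and it gives the first three assertions. By \eqref{A}, $\ddb w\geq-C_u(1+|\nabla\theta|)g$ for a constant $C_u$. As its trace is tame, so is $\ddb w$.
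\end{proof}

\subsection{Ricci limit spaces}

Let $(M_i,x_i)$ be pointed manifolds as above, with their measures normalized so that $B(x_i,1)$ has measure one. A subsequence converges in the pointed measured Gromov-Hausdorff sense to a space $(X,x)$, which is an $\mathrm{RCD}$ space and has its own heat operator $P_t$. We use the following results.

\begin{teo}[{\cite{Di}, \cite[Th. 3.3]{AHT}}]\label{conv}
The heat kernels converge. Hence, by b), if $f_i\to f$ locally uniformly and $|f_i|\leq A(1+d(x_i,\cdot))^2$ with $A$ independent of $i$, then $P_tf_i\to P_tf$ locally uniformly for each $t\in(0,4]$.
\end{teo}

\begin{teo}[{\cite{CC96,Gi}; \cite[Th. 4.4]{AH}, \cite[Lemma 1.21]{ABS}}]\label{CC}
Assume $\Ric_{M_i}\geq-\delta_i$ with $\delta_i\to0$.
\begin{enumerate}
\item If $X$ is isometric to $\R^k\times Z$, then its measure is the product of the Lebesgue measure and a measure on $Z$. In particular $P_t\ell=\ell$ and $P_t\ell^2=\ell^2+t$ for every linear function $\ell$ of norm one on $\R^k$.
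\item Let $u_i:M_i\to\R^k$ be smooth with $u_i(x_i)=0$. Suppose that on each ball $B(x_i,R)$ the gradients are bounded uniformly in $i$, $\Delta u_i\to0$ uniformly, and the Gram matrix of the gradients of the components tends to the identity in $L^1$. Then $X$ is isometric to a product $\R^k\times Z$ in such a way that a subsequence of $u_i$ converges to the projection onto $\R^k$.
\end{enumerate}
\end{teo}

\begin{teo}[\cite{CN12,Ki}]\label{dim}
There is a unique $k$, the essential dimension of $X$, such that the $k$-regular points have full measure. The essential dimension is lower semicontinuous under pointed measured Gromov-Hausdorff convergence with uniform bounds on the dimension and on the Ricci curvature from below.
\end{teo}

Finally, every $1$-Lipschitz function $f$ on $X$ is a locally uniform limit of $1$-Lipschitz functions on $M_i$. Indeed, if $\phi_i$ is an $\epsilon_i$-approximation defined on a large ball $B_i\subset M_i$, then
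\begin{equation}\label{mcshane}
h_i(y):=\inf_{y'\in B_i}\big(f(\phi_i(y'))+d(y,y')\big)
\end{equation}
is $1$-Lipschitz and differs from $f\circ\phi_i$ by at most $\epsilon_i$ on $B_i$. The same formula works for any convergent sequence of metric spaces.

\section{Some estimates for the heat operator}

\subsection{Heat operator and complex Hessian}

The first lemma is the domination of the heat semigroup on $(1,1)$-forms by the scalar one. For $K=0$ its first inequality goes back to \cite{NT}. For semigroup domination in general, and for its use together with the commutation with $d$, see \cite{Gu,Bei}.

\begin{lemma}\label{dom}
Let $h$ be Lipschitz and $v_s:=P_sh$. For $s,t>0$ with $s+t\leq4$ we have
\begin{align}
|\ddb v_{s+t}|^2&\leq e^{2nKt}P_t|\ddb v_s|^2,\label{dom1}\\
te^{-2nKt}|\ddb v_{s+t}|^2&\leq P_t|\partial v_s|^2-e^{-nKt}|\partial v_{s+t}|^2.\label{dom2}
\end{align}
Moreover $u:=P_1h$ is admissible, and $\partial u$, $\ddb u$, $\partial\Delta u$, $\ddb\Delta u$ are bounded by $C\,\mathrm{Lip}(h)$.
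\end{lemma}

\begin{proof}
Put $Y:=|\ddb v|^2$ and $W:=|\partial v|^2$. By \eqref{boch1} and \eqref{boch2},
$$(\partial_t-\Delta)Y\leq2nKY,\qquad(\partial_t-\Delta)W\leq-Y+nKW.$$
The function $W$ is bounded by c). Integrating the second inequality against a cut-off shows that the average of $Y$ over $B(y,1)\times[s/2,4]$ is bounded independently of $y$. The first inequality and the mean value inequality then imply that $Y$ is bounded on $M\times[s,4]$. Now
$$e^{-2nKt}Y(s+t)\qquad\text{and}\qquad te^{-2nKt}Y(s+t)+e^{-nKt}W(s+t)$$
are bounded subsolutions, so d) gives \eqref{dom1} and \eqref{dom2}.

From \eqref{dom2} and c) we get $|\ddb P_th|\leq Ct^{-1/2}\mathrm{Lip}(h)$, and then $|\ddb P_tf|\leq Ct^{-1}\|f\|_\infty$ for bounded $f$. By uniqueness of bounded solutions, $\Delta u=P_{1/2}f$ with $f=\Delta v_{1/2}$. The last assertion follows.
\end{proof}

We also need the inequality of Cao and Ni \cite{CaoNi} for $K>0$, with an error term that is linear in the heat kernel. The proof follows theirs.

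\begin{prop}\label{harnack}
Fix $x\in M$ and write $p=p(t,x,\cdot)$. For $0<t\leq1$ the Hermitian form $\Theta:=\ddb p+(p/t+4Kb)g$ satisfies
$$\Theta_{\alpha\bar\beta}\geq\frac{p_\alpha p_{\bar\beta}}{p},\qquad\qquad\tr\Theta\leq\frac{2b}{t}.$$
\end{prop}

\begin{proof}
We have $\tr\Theta=\Delta p+np/t+4nKb$. So the second inequality follows from $c\geq n$ and $4nK\leq1$.

For the first one let $v:=p(t+s,x,\cdot)+s$ with $0<s\leq1$, and put
$$l:=\log v,\qquad H:=\ddb l,\qquad B:=tl_t+c.$$
It suffices to prove that $H+(1/t+4KB)g\geq0$, and then to let $s\to0$. The function $p(s/2,x,\cdot)$ is bounded. Hence, by c) and the proof of Lemma \ref{dom}, $\partial l$ and $H$ are bounded on $M\times[0,1]$. By a) we have $|tl_t|\leq B$ and $tl_t+n\leq B$.

Let $\mathcal L:=\partial_t-\Delta-l_{\bar\gamma}\nabla_\gamma-l_\gamma\nabla_{\bar\gamma}$. From $l_t=\Delta l+|\partial l|^2$ we get $\mathcal Ll_t=0$, so $\mathcal LB=l_t$. Let $\varphi:=\eta e^{At}\rho$ with $\eta>0$, where $A$ is independent of $\eta$ and so large that $\mathcal L\varphi>nK\varphi$. Put
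$$a:=1/t+4KB+\varphi,\qquad S:=H+ag.$$
The form $S$ is positive for small $t$, and also outside a compact set. Suppose it is not positive on $M\times(0,1]$. Then there is a first time at which it has a unit null vector $e_1$ at some point, and there $(\mathcal LS)_{1\bar1}\leq0$. Diagonalize $H$ at this point, with eigenvalues $H_\gamma\geq H_1=-a$. Applying \eqref{A} and \eqref{B} to $l$ gives
$$(\mathcal LH)_{1\bar1}\geq a^2+\sum_\gamma R_{1\bar1\gamma\bar\gamma}(H_\gamma-H_1)+R_{1\bar1\gamma\bar\lambda}l_{\bar\gamma}l_\lambda\geq a^2-K(l_t+na).$$
Since $a^2\geq t^{-2}+8KB/t$ and $\mathcal La=-t^{-2}+4Kl_t+\mathcal L\varphi$, we obtain
$$(\mathcal LS)_{1\bar1}\geq\frac{KB}{t}(8-4-1-4nKt)+\mathcal L\varphi-nK\varphi>0.$$
This is a contradiction. So $S>0$, and we let $\eta\to0$.
\end{proof}

In particular $|\partial p|^2\leq2pb/t$ and $|\ddb p|\leq Cb/t$. Thus these derivatives also have Gaussian decay.

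\subsection{Heat operator and critical points}

We can now prove Th.~\ref{freqx}. We keep the notation $E$, $\nu$, $\kappa$ of the introduction.

\begin{teo}\label{freq}
There are $\varepsilon_0(n),C(n)>0$ with the following property. Let $u$ be admissible and non-constant, let $0<\varepsilon\leq\varepsilon_0$ and $\tau\in[1/2,1]$. If $K\leq\varepsilon$, $\kappa^2\leq\varepsilon^2E(\tau)$ and $\nu(\tau)\leq\varepsilon$, then $\nu\leq C\varepsilon$ on $(0,\tau]$, and $du(x)\neq0$.
\end{teo}

\begin{proof}
For a tame function $f\geq0$ we write $[f]:=\int_Mfb$. If $F(t)=P_tf(x)$, then $[f]=tF'+cF$. In particular $[w]=(\nu+c)E$, so $\nu>-c$. Put
$$q(t)^2:=[\,|\theta|^2]+t\,[\,|\nabla\theta|^2].$$

Our first goal is a differential inequality for $\nu$ on $(0,1]$. By \eqref{A},
$$\sigma_{\alpha\bar\beta}:=w_{\alpha\bar\beta}+(Kw+2|\partial u||\nabla\theta|)g_{\alpha\bar\beta}\geq u_{\gamma\alpha}u_{\bar\gamma\bar\beta}\geq0.$$
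We pair this with Prop.~\ref{harnack} and use the Cauchy-Schwarz inequality:
\begin{equation}\label{pair}
\int_M\sigma_{\alpha\bar\beta}\Theta_{\beta\bar\alpha}\geq\int_M\frac{1}{p}\sum_\gamma|u_{\gamma\alpha}p_{\bar\alpha}|^2\geq\frac{|J|^2}{E},\qquad\text{where }J:=\int_Mu_{\bar\gamma}u_{\gamma\alpha}p_{\bar\alpha}.
\end{equation}
To evaluate the two sides we use the identities
$$E'=\int_Mp\,\Delta w=-\int_Mw_\alpha p_{\bar\alpha},\qquad E''=\int_M\Delta w\,\Delta p=\int_Mw_{\alpha\bar\beta}p_{\beta\bar\alpha}.$$
The last one holds because, $g$ being K\"ahler, the difference of the integrands is the divergence of $w_{\alpha\bar\beta}p_\beta-(\Delta w)p_\alpha$. All these integrations by parts are allowed. Indeed $M$ is complete, and the vector fields involved and their divergences are integrable by Lemma \ref{tame} and the Gaussian decay.

Since $\tr\Theta\leq2b/t$, the left side of \eqref{pair} is at most
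$$E''+\frac{E'}{t}+4K(tE''+cE')+\frac{2K}{t}[w]+\frac{4}{t^{3/2}}[w]^{1/2}q.$$
For the right side, note that $E'+J=-\int_Mu_\gamma\theta_{\alpha\bar\gamma}p_{\bar\alpha}$. As $|\partial p|^2/p\leq2b/t$, we get $|E'+J|\leq(2E/t)^{1/2}q$. Hence
$$|J|^2\geq(E')^2-2|E'|(2E/t)^{1/2}q.$$
Now multiply \eqref{pair} by $t^2/E$ and use $t^2E''/E=t\nu'+\nu^2-\nu$. The result is
$$(1+4Kt)(t\nu'+\nu^2-\nu)+(1+4Kct)\nu+2Kt(\nu+c)\geq\nu^2-\big(2\sqrt2\,|\nu|+4\sqrt{\nu+c}\big)\,q\sqrt{t/E}.$$
Apart from $t\nu'$, the terms containing neither $K$ nor $q$ cancel. Therefore
\begin{equation}\label{ode}
\nu'\geq-C\Big(K+\frac{q}{\sqrt{tE}}\Big)\qquad\text{whenever }\nu\leq1.
\end{equation}

Next we estimate $q$. Let $F_1(t):=P_t|\theta|^2(x)$ and $F_2(t):=P_t|\nabla\theta|^2(x)$. Integrating by parts in $t$, and dropping the non-positive terms, we find
$$\int_0^1t^{-3/4}q^2\,dt\leq F_1(1)+c\int_0^1t^{-3/4}F_1\,dt+F_2(1)+c\int_0^1F_2\,dt.$$
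By a) we have $F_2(1)\leq2^c\int_1^2F_2\,dt$. So the right side is at most $C\kappa^2$, and Cauchy-Schwarz gives
\begin{equation}\label{qint}
\int_0^1t^{-3/4}q\,dt\leq C\kappa.
\end{equation}

Suppose now that $\nu\leq1/2$ on an interval $[t_1,\tau]$. Then $E(t)\geq E(\tau)\sqrt t$ on this interval. By \eqref{ode} and \eqref{qint}, on $[t_1,\tau]$ we have
$$\nu\leq\nu(\tau)+CK+C\kappa E(\tau)^{-1/2}\leq C\varepsilon.$$
Choose $\varepsilon_0\leq1/(8n)$ with $C\varepsilon_0<1/2$. By continuity, $\nu\leq C\varepsilon$ and $E(t)\geq E(\tau)\sqrt t$ hold on all of $(0,\tau]$.

Finally, suppose that $du(x)=0$. Since $w$ is smooth and bounded, $w\leq C_ud(x,\cdot)^2$ for some constant $C_u$. Then b) gives $E(t)=O(t)$ as $t\to0$, contradicting $E(t)\geq E(\tau)\sqrt t$.
\end{proof}

The next proposition shows that almost linear functions satisfy the above hypotheses after smoothing.

\begin{prop}\label{linear}
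Let $(M_i,x_i)$ satisfy $\BK\geq-K_i$ with $K_i\to0$, and converge to $(\R^k\times Z,(0,z))$. Let $h_i:M_i\to\R$ be uniformly Lipschitz and converge locally uniformly to a linear function $\ell$ of norm one on $\R^k$. Let $E_i$, $\nu_i$ be the energy and frequency of $u_i:=P_1h_i$ at $x_i$. Then $u_i\to\ell$ locally uniformly,
$$E_i(1/2)\to1/2,\qquad\limsup_{i\to\infty}\ \sup_{(0,1/2]}\nu_i\leq0,$$
and $du_i(x_i)\neq0$ for large $i$.
\end{prop}

\begin{proof}
It suffices to argue along subsequences, so we may assume that the measures converge. Put $v_{i,s}:=P_sh_i$. By Th.~\ref{conv} and Th.~\ref{CC}, $v_{i,s}\to\ell$ and $P_t(v_{i,s}^2)(x_i)\to t$. Define
$$\Lambda_i(s,t):=P_t|\partial v_{i,s}|^2(x_i).$$
For $0<s<T\leq4$ we have $\frac{d}{ds}P_{T-s}(v_{i,s}^2)(x_i)=-2\Lambda_i(s,T-s)$. So the average of $s\mapsto\Lambda_i(s,T-s)$ over any compact subinterval of $(0,T)$ tends to $1/2$. By \eqref{dom2}, $e^{-nK_is}\Lambda_i(s,T-s)$ is non-increasing in $s$. It follows that
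$$\Lambda_i(s,t)\to1/2\qquad\text{for all }s,t>0\text{ with }s+t\leq4.$$
For fixed $s$ the convergence is locally uniform in $t$, because $t^c\Lambda_i(s,t)$ is monotone in $t$. As $E_i=\Lambda_i(1,\cdot)$, both $E_i(1/2)$ and $E_i(1)$ tend to $1/2$. By the mean value theorem there are $\tau_i\in[1/2,1]$ with $\nu_i(\tau_i)\to0$.

Let $\theta_i:=\ddb u_i$. Applying first \eqref{dom1} and then \eqref{dom2}, we obtain
$$P_t|\theta_i|^2(x_i)\leq CP_{t+1/2}|\ddb v_{i,1/2}|^2(x_i)\leq C\Big(\Lambda_i(\tfrac14,t+\tfrac34)-e^{-nK_i/4}\Lambda_i(\tfrac12,t+\tfrac12)\Big).$$
The right side tends to zero uniformly for $t\in[0,2]$. Integrating \eqref{boch2} against the heat kernel gives
$$\int_0^2P_t|\nabla\theta_i|^2(x_i)\,dt\leq P_2|\theta_i|^2(x_i)+\int_0^2P_t\big(2nK_i|\theta_i|^2+2|\ddb\Delta u_i||\theta_i|\big)(x_i)\,dt.$$
This also tends to zero, since $\ddb\Delta u_i$ is uniformly bounded by Lemma \ref{dom}. Hence the quantity \eqref{kappa} for $u_i$ tends to zero, and Th.~\ref{freq} applies with $\varepsilon=\varepsilon_i\to0$.
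\end{proof}

\section{Geometric and topological applications}

\subsection{Applications to almost splitting}

We first describe the maps $P_1h_i$ at arbitrarily small scales.

\begin{prop}\label{blow}
Let $(M_i,x_i)$ be as in Prop.~\ref{linear}. Let $h_i:M_i\to\R^k$ be uniformly Lipschitz and converge locally uniformly to the projection onto $\R^k$. Put $u_i:=P_1h_i$, and let $r_i\in(0,1]$ be arbitrary. After passing to a subsequence, there are $\varepsilon_i\to0$ and $T_i\in GL(k,\R)$ with $\|T_i\|\leq\sqrt2\,r_i^{-\varepsilon_i}$ such that
\begin{enumerate}
\item $(M_i,r_i^{-2}g_i,x_i)$ converges to a product $\R^k\times Z'$;
\item $\tilde u_i:=r_i^{-1}T_i(u_i-u_i(x_i))$ converges to the projection onto $\R^k$.
\end{enumerate}
\end{prop}

\begin{proof}
If a subsequence of $r_i$ has a positive limit, we take $T_i=\mathrm{Id}$. So assume $r_i\to0$. In this proof constants may depend on $k$ and on the Lipschitz bound, and we often omit the index $i$.

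For $\xi\in\R^k\setminus\{0\}$ let $u_\xi:=\langle u,\xi\rangle$, and let $w_\xi$, $E_\xi$, $\nu_\xi$ be the corresponding quantities at $x=x_i$. Apply Prop.~\ref{linear} along arbitrary convergent sequences of unit vectors. We obtain $0<\varepsilon_i\to0$ such that, for large $i$ and all unit $\xi$, we have $E_\xi(1/2)\geq1/4$ and $\nu_\xi\leq\varepsilon_i$ on $(0,1/2]$. Therefore
\begin{equation}\label{growth}
E_\xi(s)\geq\tfrac14s^{\varepsilon_i},\qquad E_\xi(t)\leq(t/s)^{\varepsilon_i}E_\xi(s)\qquad\text{for }0<s\leq t\leq1/2.
\end{equation}

We derive two estimates for unit $\xi$. First, by \eqref{boch1} and Lemma \ref{dom} we have $\Delta w_\xi\geq\frac12|\nabla^2u_\xi|^2-C$. Together with \eqref{growth} this gives
\begin{equation}\label{hess}
r^2P_{r^2}|\nabla^2u_\xi|^2(x)\leq2r^2E_\xi'(r^2)+Cr^2\leq(2\varepsilon_i+Cr)E_\xi(r^2).
\end{equation}
Second, let $y\in M$ and $t:=\max\{r^2,d(x,y)^2\}$. If $t\leq1/4$, then $\Delta w_\xi\geq-C$, the Harnack inequality in a) and \eqref{growth} give
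$$w_\xi(y)\leq P_tw_\xi(y)+Ct\leq CE_\xi(2t).$$
If $t>1/4$, then $w_\xi(y)\leq C\leq4CE_\xi(1/2)$. In both cases \eqref{growth} yields, once $\varepsilon_i\leq1/2$,
\begin{equation}\label{grad}
w_\xi(y)\leq C\big(1+d(x,y)/r\big)E_\xi(r^2).
\end{equation}
By homogeneity, \eqref{grad} and the inequality between the outer terms of \eqref{hess} hold for all $\xi\neq0$.

Let $G$ be the positive symmetric matrix with $\langle G\xi,\xi\rangle=2E_\xi(r^2)$, and put $T:=G^{-1/2}$. The bound for $\|T\|$ follows from \eqref{growth}. From now on we use the metric $r^{-2}g$, with its distance and its heat operator. Let $\Gamma$ be the Gram matrix of the gradients of the components of $\tilde u$. We have shown that
$$P_1\Gamma(x)=\mathrm{Id},\qquad|\nabla\tilde u|^2\leq C(1+d(x,\cdot)),\qquad P_1|\nabla^2\tilde u|^2(x)\to0.$$
Also $|\Delta\tilde u|\leq Cr\|T\|\to0$.

By the lower bound in b), the average of $|\nabla^2\tilde u|^2$ over each ball $B(x,R)$ tends to zero. By the Poincar\'e inequality, a subsequence of $\Gamma$ tends to one constant matrix in $L^1$ on every such ball. The upper bound in b) and the linear growth of $\Gamma$ allow us to pass to the limit in $P_1\Gamma(x)=\mathrm{Id}$. So this matrix is the identity. The second point of Th.~\ref{CC} concludes the proof.
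\end{proof}

\begin{proof}[Proof of Th.~\ref{splitx}]
Suppose not. Then there are $\delta_i\to0$ and manifolds $(M_i,x_i)$ with $\BK\geq-\delta_i$ which are $(k,\delta_i)$-split at scale $1$ but not $(k,\varepsilon)$-split at some scale $r_i\leq1$. A subsequence converges to a product $\R^k\times Z$, and \eqref{mcshane} provides maps $h_i$ as in Prop.~\ref{blow}. The first point of that proposition contradicts the choice of $r_i$.
\end{proof}

The two statements in the next corollary fail under a lower Ricci bound, even without collapse \cite{CN13}.

\begin{cor}
We have the following properties.
\begin{enumerate}
\item Let $X$ be as in Th.~\ref{mfdx}. If one tangent cone at $x\in X$ splits off $\R^m$, then all tangent cones at $x$ do.
\item Let $M$ be a complete K\"ahler manifold with $\BK\geq0$. If one tangent cone at infinity splits off $\R^m$, then $M$ splits off $\R^m$ isometrically.
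\end{enumerate}
\end{cor}

\begin{proof}
For the first point fix $\varepsilon>0$ and take $\delta$ from Th.~\ref{splitx}. There is $r\leq\sqrt\delta$ such that $X$ is $(m,\delta/2)$-split at $x$ at scale $r$. We apply Th.~\ref{splitx} to $(M_i,r^{-2}g_i)$ and let $i\to\infty$. It follows that $X$ is $(m,2\varepsilon)$-split at $x$ at all scales below $r$. Since $\varepsilon$ is arbitrary, the claim follows. For the second point apply Prop.~\ref{blow} to $M_i=(M,r_i^2g)$, where $r_i\to0$ defines the given cone. The rescaled sequence is then $M$ itself.
\end{proof}

\subsection{Applications to limit spaces}

\begin{proof}[Proof of Th.~\ref{mfdx}]
If $k=0$, then $X$ is a point and the statement is trivial. Let $k\geq1$. Fix a $k$-regular point $x$, points $x_i\in M_i$ converging to $x$, a number $\eta>0$ and a sequence $\lambda_j\to0$. Let $X^j$ and $M_i^j$ denote $X$ and $M_i$ with distances divided by $\lambda_j$. Then $(X^j,x)\to(\R^k,0)$, and $M_i^j$ has $\BK\geq-\lambda_j^2$.

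Using \eqref{mcshane}, choose maps $h^j:X^j\to\R^k$ and $h_i^j:M_i^j\to\R^k$ with $1$-Lipschitz components, such that $h^j\to\mathrm{Id}$ as $j\to\infty$ and $h_i^j\to h^j$ as $i\to\infty$. Put $u_i^j:=P_1h_i^j$, computed on $M_i^j$. There are indices $i(j)$ such that, for every choice of $i_j\geq i(j)$, we have $(M^j_{i_j},x_{i_j})\to(\R^k,0)$ and $h^j_{i_j}\to\mathrm{Id}$. Prop.~\ref{linear} and Prop.~\ref{blow} apply to such sequences. After subtracting constants, they also apply with any base points in $B(x_{i_j},1/2)$.

We claim that for all large $j$ the following hold on the ball $B(x_i,1/2)\subset M_i^j$.
\begin{itemize}
\item[(i)] For $i\geq i(j)$ the map $u_i^j$ is a submersion.
\item[(ii)] For each $s>0$ and all sufficiently large $i$, we have
$$|u_i^j(y)-u_i^j(y')|\geq\tfrac12d(y,y')^{1+\eta}\qquad\text{whenever }d(y,y')\geq s.$$
\end{itemize}
If (i) failed for infinitely many $j$, there would be $i_j\geq i(j)$, points $y_j$ and unit vectors $\xi_j$ with $d\langle u^j_{i_j},\xi_j\rangle(y_j)=0$. This contradicts Prop.~\ref{linear}.

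Suppose that (ii) fails for infinitely many $j$, with $s=s_j$. For each such $j$ it fails for arbitrarily large $i$. Choose such an index $i_j\geq i(j)$ so large that $M^j_{i_j}$ and $X^j$ are $(s_j/j)$-close on the balls of radius $j$. Let $y_j,y_j'$ violate the inequality, and put $r_j:=d(y_j,y_j')\in[s_j,1]$. By Prop.~\ref{blow}, a subsequence of $(M^j_{i_j},r_j^{-1}d,y_j)$ converges to some $\R^k\times Z'$.

By the choice of $i_j$, this space is also a limit of rescalings of $X$, with moving base points. By Th.~\ref{dim} its essential dimension is at most $k$. If the geodesic space $Z'$ were not a point, every tangent cone of $\R^k\times Z'$ would contain $\R^k\times[0,1]$, and so could not be $\R^m$ with $m\leq k$. Hence $Z'$ is a point. The second point of Prop.~\ref{blow} now gives
$$r_j^{-1}\big|T_j\big(u^j_{i_j}(y_j')-u^j_{i_j}(y_j)\big)\big|\to1.$$
Since $\|T_j\|\leq\sqrt2\,r_j^{-\varepsilon_j}$ and $\varepsilon_j\to0$, this contradicts the choice of $y_j,y_j'$. The claim is proved.

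Fix a large $j$ and drop it from the notation. By Th.~\ref{conv}, $u_i$ converges to a Lipschitz map $u:X\to\R^k$. Subtracting constants, we may assume $u_i(x_i)=u(x)=0$. By (ii),
\begin{equation}\label{holder}
\tfrac12d(y,y')^{1+\eta}\leq|u(y)-u(y')|\leq C\,d(y,y')\qquad\text{on }B(x,1/2).
\end{equation}
Let $D\subset\R^k$ be the open ball of radius $4^{-2-\eta}$ about $0$, and put
$$V_i:=u_i^{-1}(D)\cap B(x_i,1/2),\qquad V:=u^{-1}(D)\cap B(x,1/2).$$
By (ii) with $s=1/4$, we have $V_i\subset B(x_i,1/4)$ for large $i$. Together with (i), this shows that $u_i:V_i\to D$ is a proper submersion. As $D$ is a ball, Ehresmann's theorem shows that it is onto and is a trivial bundle $D\times F_i$, with $F_i$ a closed manifold of dimension $2n-k$.

Passing to the limit we get $u(V)=D$. So by \eqref{holder} $u:V\to D$ is a bi-H\"older homeomorphism, and the bundle maps $u^{-1}\circ u_i:V_i\to V$ converge to the identity. By (ii), the diameter in $M_i$ of the fibre over $0$ tends to zero. Hence for large $i$ any two of its points are joined by a geodesic inside $V_i\cong D\times F_i$, and so $F_i$ is connected.

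Finally, the union of the sets $V$ is open and contains all $k$-regular points. It therefore has full measure, and so it is dense.
\end{proof}

\subsection{Applications to fibrations}

\begin{proof}[Proof of Th.~\ref{fibx}]
It suffices to consider a sequence $M_i$ with $\BK\geq-1$ and $\epsilon_i$-approximations $\phi_i:M_i\to N$, where $\epsilon_i\to0$, and to construct for large $i$ fibre bundle maps $f_i$ with connected fibres and $\sup d(f_i,\phi_i)\to0$.

Embed $N$ isometrically in some $\R^L$. Let $\Pi$ be the nearest point projection onto $N$, defined on a tubular neighbourhood. By \eqref{mcshane} there are maps $H_i:M_i\to\R^L$ whose components are $1$-Lipschitz and $\epsilon_i$-close to those of $\phi_i$. Put
$$r_i:=\sqrt{\epsilon_i},\qquad U_i:=P_{r_i^2}H_i,\qquad f_i:=\Pi\circ U_i.$$
By b), $|U_i-H_i|=O(r_i)$ uniformly. So $f_i$ is defined and smooth for large $i$, and $\sup d(f_i,\phi_i)\to0$.

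Suppose that, along a subsequence, $df_i$ is not surjective at a point $x_i$. We may assume that $f_i(x_i)\to y\in N$. The differential of $\Pi$ at $U_i(x_i)$ is surjective, and its kernel is the normal space of $N$ at $f_i(x_i)$. Hence there are unit vectors $\xi_i\in T_{f_i(x_i)}N$ with
\begin{equation}\label{crit}
d\langle U_i,\xi_i\rangle(x_i)=0.
\end{equation}
We may assume that $\xi_i\to\xi\in T_yN$.

Since $r_i\to0$ and $\epsilon_i/r_i\to0$, the manifolds $(M_i,r_i^{-2}g_i,x_i)$ converge to the Euclidean space $T_yN$. They satisfy $\BK\geq-r_i^2$. On them the functions $h_i:=r_i^{-1}\langle H_i-H_i(x_i),\xi_i\rangle$ are uniformly Lipschitz and converge to $\langle\cdot,\xi\rangle$. In the rescaled metric, $P_1h_i$ equals $r_i^{-1}\langle U_i,\xi_i\rangle$ up to an additive constant. So \eqref{crit} contradicts Prop.~\ref{linear}.

Thus $f_i$ is a submersion for large $i$, and a fibre bundle by Ehresmann's theorem. Join two points of one fibre by a minimizing geodesic. Its length tends to zero uniformly as $i\to\infty$, so its image is a loop in a small ball of $N$. The bundle is trivial over that ball, so the two points lie in the same component of the fibre. Hence the fibres are connected.
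\end{proof}

\begin{rem}
We do not claim that the fibration is an almost Riemannian submersion, as it is in \cite{Ya}. Indeed Th.~\ref{freq} gives $du(x)\neq0$ but no uniform lower bound for $|du(x)|$. The same limitation is present in \cite{HH}.
\end{rem}

\end{document}
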